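\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\doc}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\pt}[1]{\medskip\noindent\textbf{#1.} }
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\N}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\begin{center}
{\Large\bf Rayleigh's law in homogenization\\[0.2cm]
of the wave equation with random coefficients}
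\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\em Abstract.}
{\small We consider the wave equation in $\R^d$, $d\ge2$, with the operator $A=-\dv a\nabla$. The matrix $a$ is a uniformly elliptic function of a Gaussian field with finite range of dependence, and its contrast is arbitrary. We prove that the averaged wave with a small wave vector $k$ evolves as $e^{-it\omega(k)-|t|\gamma(k)}$, up to an error $O(|k|^\delta)$, for $|t|\le|k|^{-d-1-\delta}$. The damping rate $\gamma$ is homogeneous of degree $d+1$ and is expressed through the correctors. This is Rayleigh's law of scattering. As a consequence, for the coefficients $a(x/\e)$ the solution admits a deterministic approximation in $L^2$ for $t=o(\e^{-d})$, and admits none for $t$ of order $\e^{-d}$ if $\gamma>0$. Earlier estimates did not go beyond $t\sim\e^{-d/2}$.}

\section{Introduction}

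On a fixed time interval, solutions of the equation
\begin{equation}\label{wave}
\partial_t^2u+A^\e u=0,\qquad A^\e=-\dv a(x/\e)\nabla,
\end{equation}
are close to solutions of the wave equation with the constant homogenized matrix. On long intervals dispersion appears, and the effective equation must be supplied with terms of higher order. For periodic $a$, such equations describe the solution up to times $\e^{-n}$ with any $n$, see \cite{DLS}, \cite{BG}, \cite{DGR}.

For random $a$ with short-range correlations, the strongest results known to us are those of Benoit and Gloria \cite{BG} and of Duerinckx, Gloria and Ruf \cite{DGR}. In this case only about $d/2$ stationary correctors exist. The discrepancy of a two-scale expansion is at best of order $\e^{d/2}$, and the energy inequality multiplies it by $t$. So these results cover times no longer than $\e^{-d/2}$.

Physics predicts a much longer time. According to the law that goes back to Rayleigh \cite{R}, a long wave with wave vector $k$ loses its amplitude by scattering at a rate of order $|k|^{d+1}$. For (\ref{wave}) this corresponds to $t\sim\e^{-d}$. The scattering time has been reached rigorously for weak disorder: see \cite{EY} and \cite{BDH} for Schr\"odinger operators and \cite{LS} for lattice waves. There the small parameter is the amplitude of the randomness. For a fixed medium, to our knowledge, both homogenization up to $t\sim\e^{-d}$ and Rayleigh's law have remained open. We prove both for Gaussian coefficient fields of arbitrary contrast.

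Our starting point is the method of operator estimates of Zhikov and Pastukhova \cite{ZP}, in the form given to it in \cite{P}. One works with a coercive resolvent equation in the whole space, writes the discrepancy of the first approximation through a skew-symmetric potential, and integrates over an additional shift parameter. We need the resolvent near the spectrum, where coercivity fails. We restore coercivity by adding to $A^\e$ a smoothing operator that acts only on long waves, and we remove this operator afterwards by an exact identity. What remains is a random matrix on $\Z^d$. The method of \cite{P}, combined with large-scale regularity, shows that its fluctuations are of order $\e^{d/2}$ and finds their leading term. Thus a medium of any contrast is reduced to a weakly disordered one.

For this matrix we follow the scheme that Black, Drogin and Hern\'andez \cite{BDH} devised for the Anderson model: Gaussian integration by parts, concentration of resolvent entries, and an a priori bound that comes from the curvature of the energy surface. Our matrix depends nonlinearly on the noise and on the spectral parameter. We obtain the a priori bound in another way, by the continuity argument usual for local laws \cite{EY2} and a large values argument of Hal\'asz--Montgomery type \cite{M}. The tensor that enters the damping rate is the one that governs fluctuations in elliptic homogenization \cite{MO}, \cite{DGO}. Our expansion of the dispersion law is a time-dependent counterpart of the result of Duerinckx \cite{D} on averaged solutions of elliptic equations.

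\section{Main results}

\pt{2.1} Let $d\ge2$, let $W$ be the white noise on $\R^d$, and let
\[
a(x)=a_0\big((c_0*W)(x)\big),\qquad A=-\dv a\nabla .
\]
Here $c_0\in C_0^\infty(B_1)$ is real, and $a_0$ is a $C^2$ function on $\R$ with bounded derivatives. Its values are real symmetric matrices with $\la I\le a_0\le I$, where $\la\in(0,1]$ is arbitrary.

We write $\|\cdot\|$ for the norms of $L^2(\R^d)$ and $\ell^2(\Z^d)$ and for the corresponding operator norms. The norm of $L^p$ on the probability space is $\|\cdot\|_p$. Further, $\br x=(1+|x|^2)^{1/2}$ and $|F|_B=(|B|^{-1}\int_B|F|^2)^{1/2}$. Constants in $\lesssim$ and $O(\cdot)$ depend on $d,\la,a_0,c_0$ and on the exponents $m,p$ when these occur. An estimate containing $m$ is asserted for every $m$.

Let $D_w$, $w\in\R^d$, be the Malliavin derivative with respect to $W$. The function
\[
D_wa(v)=a_0'\big((c_0*W)(v)\big)\,c_0(v-w)
\]
is bounded and vanishes for $|v-w|\ge1$. Put $\N=\int_0^\infty e^{-s}P_s\,ds$, where $P_s$ is the Ornstein--Uhlenbeck semigroup.

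Let $\vp_i$ be the correctors and $\bar a$ the homogenized matrix (see Section 3), and put $h(k)=k\cdot\bar ak$. Define a stationary field of real symmetric matrices by
\[
(X_w)_{ij}=\int(e_i+\nabla\vp_i)\cdot D_wa\,(e_j+\nabla\vp_j)\,dv,\qquad X=X_0 .
\]
The damping rate is
\begin{equation}\label{gamma}
\gamma(k)=\frac{\pi}{2(2\pi)^d\sqrt{h(k)}}\int_{h(k')=h(k)}
\EE\big[(k\cdot Xk')\,\N(k\cdot Xk')\big]\,\frac{dS(k')}{|\nabla h(k')|}.
\end{equation}
It is nonnegative and homogeneous of degree $d+1$. A simple condition for $\gamma>0$ is given in Section 9.

\pt{2.2} Consider the operator $-(\nabla+ik)\cdot a(\nabla+ik)$ on square integrable stationary fields, and let $\nu_k$ be its spectral measure for the constant function $1$. This is a probability measure on $[0,\infty)$, weakly continuous in $k$. By stationarity, for bounded continuous $F$ the operator $\EE F(A)$ is the Fourier multiplier with symbol $\int F\,d\nu_k$. In particular, $\EE e^{-it\sqrt A}$ has the symbol
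\[
U(k,t)=\int e^{-it\sqrt E}\,d\nu_k(E).
\]
Throughout the paper
\[
\beta=\frac1{6d},\qquad\delta=\frac{\beta}{100},\qquad
L(s)=\begin{cases}|\ln s|,&d\text{ even},\\1,&d\text{ odd}.\end{cases}
\]

\begin{theorem}\label{main}
There are $k_0>0$ and a positive function $\omega(k)$, $0<|k|\le k_0$, such that
\begin{equation}\label{ray}
\big|U(k,t)-e^{-it\omega(k)-|t|\gamma(k)}\big|\lesssim|k|^\delta\qquad\text{for }|t|\le|k|^{-d-1-\delta}.
\end{equation}
Moreover, there is an even real polynomial $P(k)=h(k)+O(|k|^4)$ of degree at most $d+1$ such that
\begin{equation}\label{disp}
|\omega(k)^2-P(k)|\lesssim|k|^{d+2}L(|k|).
\end{equation}
\end{theorem}

Let us restate this in terms of (\ref{wave}). Put $u^\e(t)=e^{-it\sqrt{A^\e}}f$. For real $f$, the real part of $u^\e$ solves (\ref{wave}) with the data $(f,0)$. The effective equation is $\partial_t^2u+\e^{-2}P(-i\e\nabla)u=0$. We denote by $\bar u^\e(t)$ its solution with the Fourier transform $e^{-it\sqrt{P(\e\xi)}/\e}\hat f(\xi)$. For $d=2$ we have $P=h$, so this is the usual homogenized equation.

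\begin{cor}\label{cor}
{\rm(i)} Let $\hat f$ be supported in a compact set $K\subset\R^d\setminus\{0\}$. Then for $\e\le\e_K$ and all $t\in\R$
\[
\EE\|u^\e(t)-\bar u^\e(t)\|^2\le C_K\big(\e^\delta+|t|\e^dL(\e)\big)\|f\|^2.
\]
{\rm(ii)} Let $f\in L^2(\R^d)$ and $t_\e\e^d\to\tau\in[0,\infty)$ as $\e\to0$. Then
\[
\EE\|u^\e(t_\e)-\EE u^\e(t_\e)\|^2\longrightarrow(2\pi)^{-d}\int\big(1-e^{-2\tau\gamma(\xi)}\big)|\hat f(\xi)|^2d\xi .
\]
\end{cor}

The mean is the best deterministic approximation in mean square. So (ii) says that a deterministic description exists for $t=o(\e^{-d})$ and, if $\gamma>0$, does not exist for $t\sim\e^{-d}$.

The corollary follows at once from the theorem. The operator $\EE e^{-it\sqrt{A^\e}}$ has the symbol $U(\e\xi,t/\e)$. By unitarity, the left-hand sides in (i) and (ii) equal $2\|f\|^2-2\Re(\EE u^\e,\bar u^\e)$ and $\|f\|^2-\|\EE u^\e\|^2$, respectively. Now (i) follows from (\ref{ray}) and (\ref{disp}) for $|t|\le\e^{-d}$ and is trivial for larger $|t|$. Assertion (ii) follows from (\ref{ray}) by dominated convergence.

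Estimate (\ref{ray}) is proved in Sections 6 and 7, and (\ref{disp}) in Section 8. Sections 3--5 prepare the proof.

\section{Corrector problems}

\pt{3.1} We use the following known results, see \cite{GNO1}, \cite{GNO2} and also \cite{AKM}. The bound in (\ref{growth}) is weaker than the known one, which is logarithmic for $d=2$ and uniform for $d>2$.

\begin{prop}\label{known}
{\rm(a)} There are a constant symmetric matrix $\bar a$, $\la I\le\bar a\le I$, functions $\vp_i$ and skew-symmetric matrix fields $\sigma_i$, depending measurably on $a$, such that $\nabla\vp_i$ is stationary, $\EE\nabla\vp_i=0$, and
\[
a(e_i+\nabla\vp_i)=\bar ae_i+\dv\sigma_i,\qquad(\dv\sigma_i)_l=\textstyle\sum_j\partial_j\sigma_{ilj}.
\]
For all $p<\infty$,
\begin{equation}\label{growth}
\big\||\nabla\vp|_{B_1}\big\|_p\lesssim1,\qquad\big\||(\vp,\sigma)|_{B_1(x)}\big\|_p\lesssim\br x^{1/2}.
\end{equation}
{\rm(b)} There is a stationary field $\mathcal C_w\ge1$, with all moments finite, such that $|\nabla u|_{B_1(w)}\le\mathcal C_w|\nabla u|_{B_r(w)}$ whenever $r\ge1$ and $\dv a\nabla u=0$ in $B_r(w)$.
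\end{prop}

We also need standard facts of Gaussian analysis \cite{NP}, \cite{NPR}. The operator $\N$ is a contraction in every $L^p$, and it is positive and injective in $L^2$. It commutes with translations and with conditional expectations given the noise in a subset of $\R^d$. For Malliavin differentiable $F,F'$ and $p\ge2$,
\begin{align}
\EE[(F-\EE F)F']&=\EE\int(\N D_wF)\,D_wF'\,dw,\label{cov}\\
\|F-\EE F\|_p&\lesssim\Big\|\Big(\int|D_wF|^2dw\Big)^{1/2}\Big\|_p.\label{poin}
\end{align}
We apply these to matrix elements of resolvents. They are Lipschitz and differentiable along the Cameron--Martin space, since a shift of $W$ by $g\in L^2$ changes $a$ by $O(\|g\|)$ in $L^\infty$.

\pt{3.2} By (\ref{growth}), $X$ has all moments. The next lemma gives a law of large numbers for the tensor $Y_w=(\N X_w)\otimes X_w$.

\begin{lemma}\label{lln}
The covariance of any entries of $Y_0$ and $Y_w$ is $O(\br w^{-1/2})$.
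\end{lemma}
\doc Let $r\ge2$. Resample $W$ outside $B_{r+1}$, and mark the resulting objects by primes. Then $a=a'$ in $B_r$, so $\dv a\nabla(\vp_i-\vp_i')=0$ there. Proposition \ref{known}(b) and Caccioppoli's inequality give
\[
|\nabla(\vp-\vp')|_{B_1}\lesssim\mathcal C_0\,r^{-1}\big(|\vp|_{B_r}+|\vp'|_{B_r}\big).
\]
Since $D_0a=D_0a'$, we get $\|X-X'\|_4\lesssim r^{-1/2}$ from (\ref{growth}). Hence $\|X-X^r\|_4\lesssim r^{-1/2}$, where $X^r$ is the conditional expectation of $X$ given the noise in $B_{r+1}$. The tensor $(\N X^r)\otimes X^r$ depends only on this noise and differs from $Y_0$ by $O(r^{-1/2})$ in $L^2$. For large $|w|$, take $r=|w|/3$ and use independence. \qed

\section{On reduction to a random matrix}

\pt{4.1} From now on $\e$ is a sufficiently small number of the form $2^{-n}$, and
\[
\mu=\e^d .
\]
Fix an even function $\chi\in C_0^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. A Fourier multiplier is denoted by the same letter as its symbol. Since $\la|\xi|^2+\chi^2\ge\la\br\xi^2/2$, the operator $A^\e+\chi^2-z$ is coercive in $H^1$ for $|z|\le\la/4$. For such $z$ we put
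\[
R=(A^\e+\chi^2-z)^{-1},\qquad r_z(\xi)=(h(\xi)+\chi(\xi)^2-z)^{-1}.
\]

\begin{lemma}\label{weight}
If $u\in H^1(\R^d)$ and $(A^\e+\chi^2-z)u=f+\dv F$, then for every $x\in\R^d$
\[
\|\br{\cdot-x}^mu\|+\|\br{\cdot-x}^m\nabla u\|\lesssim\|\br{\cdot-x}^mf\|+\|\br{\cdot-x}^mF\|.
\]
\end{lemma}
\doc Let $\rho=\min(\br{(\cdot-x)/l}^m,n)$ with $l,n\ge1$. Then $|\nabla\rho|\le m\rho/l$. The kernel of $\chi^2$ is a Schwartz function, so Schur's test gives $\|\rho\chi^2\rho^{-1}-\chi^2\|\lesssim1/l$. Test the equation with $\rho^2u$. The left-hand side is the coercive form evaluated at $\rho u$, up to $O(l^{-1}\|\rho u\|_{H^1}^2)$. Fix a large $l$ and let $n\to\infty$. \qed

\pt{4.2} Let $\one_x$ be the standard basis of $\ell^2(\Z^d)$. Define $J:\ell^2(\Z^d)\to L^2(\R^d)$ by $J\one_x=\check\chi(\cdot-x)$, where $\check\chi$ is the inverse Fourier transform of $\chi$. The support of $\chi$ lies in $(-\pi,\pi)^d$, and we identify this cube with the torus $\mathbb T^d$. Therefore $\|J\|\le1$ and $JJ^*=\chi^2$. For a multiplier $g$, the operator $J^*gJ$ is the convolution on $\Z^d$ with symbol $\chi^2g$. Put
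\[
T=J^*RJ,\qquad G=I+J^*(A^\e-z)^{-1}J\quad(\Im z>0).
\]
The resolvent identity $(A^\e-z)^{-1}-R=RJJ^*(A^\e-z)^{-1}$, together with the one in the opposite order, gives
\begin{equation}\label{GT}
G=(I-T)^{-1}.
\end{equation}
Both matrices are complex symmetric and stationary under shifts of $\Z^d$. By Lemma \ref{weight},
\begin{equation}\label{Tdec}
|T_{xy}|\lesssim\br{x-y}^{-m}.
\end{equation}
The matrices $\EE T$ and $\EE G$ are convolutions, and we denote their symbols by $\hat T(\xi,z)$ and $\hat G(\xi,z)$. The function $\hat T$ is even in $\xi$, analytic in $z$, and real for real $z$. Also
\begin{equation}\label{stiel}
\hat G(\xi,z)=1+\chi(\xi)^2\int\frac{d\nu^\e_\xi(E')}{E'-z},
\end{equation}
where $\nu^\e_\xi$ is the image of $\nu_{\e\xi}$ under division by $\e^2$. In particular, $\Im\hat G\ge0$.

Whenever $G$ occurs below, we take
\[
z=E+i\eta,\qquad E\in[\la/100,\la/10],\qquad0<\eta\le\la/10,
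\]
and all estimates are uniform in $E$.

\begin{lemma}\label{basic}
We have $\Im\hat T\ge\eta|\hat T|^2$ and
\begin{equation}\label{ward}
\|G\|\lesssim\eta^{-1},\qquad\sum_x|x|^2|G_{x0}|^2\lesssim\eta^{-4},\qquad\sum_x|G_{x0}|^2\le2+2\eta^{-1}\Im G_{00}.
\end{equation}
If $G^0$ corresponds to $z_0=E+i\eta_0$ with $\eta_0\ge\eta$, then for $f,g\in\ell^2$
\begin{equation}\label{transfer}
|((G-G^0)g,f)|\le\frac{\eta_0}\eta\,(\Im G^0f,f)^{1/2}(\Im G^0g,g)^{1/2}.
\end{equation}
\end{lemma}
\doc We have $\Im T=\eta J^*R^*RJ\ge\eta T^*T$, and Jensen's inequality gives the first assertion. The first bound in (\ref{ward}) is obvious. The second follows from $[x_j,G]=G[x_j,T]G$ and (\ref{Tdec}); to justify the commutator identity, truncate $x_j$. The third follows from
\begin{equation}\label{ward2}
(\Im Gf,f)=\eta\|(A^\e-z)^{-1}Jf\|^2.
\end{equation}
Finally, $G-G^0=(z-z_0)J^*(A^\e-z)^{-1}(A^\e-z_0)^{-1}J$. By the spectral theorem, $\|(A^\e-\bar z)^{-1}v\|\le(\eta_0/\eta)\|(A^\e-z_0)^{-1}v\|$. Together with (\ref{ward2}) at $z_0$, this proves (\ref{transfer}). \qed

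\section{The first approximation and averaging over shifts}

\pt{5.1} Let $f$ be a fixed Schwartz function whose Fourier transform has compact support, and let $|z|\le\la/4$. For $x\in\R^d$ put
\[
u_x=R\big(f(\cdot-x)\big),\qquad\bar u=r_zf,\qquad
\mathcal E_x=\nabla u_x-(e_i+\nabla\vp_i)(\cdot/\e)\,\partial_i\bar u(\cdot-x),
\]
with summation over $i$. The function $\bar u$ belongs to the Schwartz class, uniformly in $z$. Constants may depend on $f$.

\begin{lemma}\label{first}
We have $\EE\|u_0-\bar u\|^2+\EE\|\mathcal E_0\|^2\lesssim\e$. Consequently,
\begin{equation}\label{That}
\|\hat T(\cdot,z)-\chi^2r_z\|_{C^m(\mathbb T^d)}\lesssim\e^{1/4}.
\end{equation}
\end{lemma}
\doc Take the first approximation $v=\bar u+\e\vp_i(\cdot/\e)\partial_i\bar u$. Since $\sigma_i$ is skew-symmetric,
\[
\dv\big((\dv\sigma_i)(\cdot/\e)\,\partial_i\bar u\big)=-\e\dv\big(\sigma_i(\cdot/\e)\nabla\partial_i\bar u\big).
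\]
Hence the discrepancy is
\[
(A^\e+\chi^2-z)(u_0-v)=\e\dv\big((a\vp_i-\sigma_i)(\cdot/\e)\nabla\partial_i\bar u\big)-(\chi^2-z)\big(\e\vp_i(\cdot/\e)\partial_i\bar u\big).
\]
By (\ref{growth}), the product of $\e(\vp,\sigma)(\cdot/\e)$ and a Schwartz function has mean square $L^2$-norm $O(\e)$. So $\EE\|u_0-v\|_{H^1}^2\lesssim\e$ by coercivity, and the first assertion follows.

Take $f=\check\chi$. Then the entries of $\EE T-J^*r_zJ$ are $O(\e^{1/2})$. They are also $O(\br{x-y}^{-2m})$, by (\ref{Tdec}). The geometric mean of these two bounds gives (\ref{That}). \qed

By Cauchy's formula, (\ref{That}) also holds for derivatives in $z$ when $|z|\le\la/5$.

\pt{5.2} We now pass from integral estimates to estimates on a single ball of radius $\e$. Write $[F]_w=|F|_{B_\e(\e w)}$.

\begin{lemma}\label{point}
For $x,w\in\R^d$,
\[
[\nabla u_x]_w\lesssim\mathcal C_w\br{x-\e w}^{-m},\qquad\big\|[\mathcal E_x]_w\big\|_8\lesssim\e^{1/12}\br{x-\e w}^{-m}.
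\]
\end{lemma}
\doc $1^\circ$ Put $\theta=\br{x-\e w}^{-m}$ and $B^j=B_{2^{-j}}(\e w)$. The function $u=u_x$ satisfies $A^\e u=F$ with $F=f(\cdot-x)-\chi^2u+zu$. By Lemma \ref{weight}, on $B_2(\e w)$ the $H^1$-norm of $u$ and the supremum of $|f(\cdot-x)-\chi^2u|$ are $O(\theta)$. The De Giorgi--Moser bound for the subsolution $|u|$ then gives $|F|\lesssim\theta$ on $B^0$.

Let $\e=2^{-n}$. For $0\le j\le n$, let $v_j\in H_0^1(B^j)$ solve $A^\e v_j=F$ in $B^j$. Then $|\nabla v_j|_{B^j}\lesssim2^{-j}\theta$. In the decomposition
\[
u=(u-v_0)+\sum_{j<n}(v_j-v_{j+1})+v_n,
\]
the function $u-v_0$ solves the homogeneous equation in $B^0$, and $v_j-v_{j+1}$ solves it in $B^{j+1}$. Apply Proposition \ref{known}(b) to each of them and sum. This proves the first estimate.

$2^\circ$ Here we integrate over the shift, as in \cite{P}. By stationarity, $\EE[\mathcal E_y]_w^2=\EE[\mathcal E_0]_{w-y/\e}^2$. Therefore
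\[
\int\EE[\mathcal E_y]_w^2\,dy=\EE\|\mathcal E_0\|^2\lesssim\e .
\]
Choose a Schwartz function $\vartheta$ with $\hat\vartheta(-\xi)=1$ on the support of $\hat f$. Then $f(\cdot-x)=\int\vartheta(x-y)f(\cdot-y)\,dy$, and by linearity $\mathcal E_x=\int\vartheta(x-y)\mathcal E_y\,dy$. The Cauchy--Schwarz inequality gives $\|[\mathcal E_x]_w\|_2\lesssim\e^{1/2}$ for every $x$. By $1^\circ$ and (\ref{growth}), $\|[\mathcal E_x]_w\|_{20}\lesssim\br{x-\e w}^{-m}$. It remains to use $\|\cdot\|_8\le\|\cdot\|_2^{1/6}\|\cdot\|_{20}^{5/6}$. \qed

\pt{5.3} Take $f=\check\chi$ and $z=E+i\eta$. Differentiation of the resolvent gives
\begin{equation}\label{DT0}
D_wT_{xy}=-\int\nabla u_x\cdot(D_wa)(\cdot/\e)\nabla u_y,
\end{equation}
without complex conjugation. The integrand is supported in $B_\e(\e w)$, so by Lemma \ref{point}
\begin{equation}\label{DT1}
|D_wT_{xy}|\lesssim\mu\,\mathcal C_w^2\br{x-\e w}^{-m}\br{y-\e w}^{-m}.
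\end{equation}
Introduce the real vector fields $b_x=\nabla(r_E\check\chi)(\cdot-x)$. On $B_\e(\e w)$ we have
\[
\nabla\bar u(\cdot-x)=b_x(\e w)+O\big((\e+\eta)\br{x-\e w}^{-m}\big).
\]
Insert this and the definition of $\mathcal E_x$ into (\ref{DT0}). Since $\beta\le1/12$, Lemma \ref{point} and H\"older's inequality yield
\begin{equation}\label{DT2}
\big\|D_wT_{xy}+\mu\,b_x(\e w)\cdot X_wb_y(\e w)\big\|_4\lesssim\mu(\e^\beta+\eta)\br{x-\e w}^{-m}\br{y-\e w}^{-m}.
\end{equation}

\section{Equation for the averaged resolvent}

\pt{6.1} Put
\[
N=\sup_{x,y}\|G_{xy}\|_4,\qquad\Delta=\sup_{x,y}\|G_{xy}-\EE G_{xy}\|_4 .
\]
For a $d\times d$ matrix $\Lambda$, let $Q[\Lambda]=\EE[(\N X)\Lambda X]$. Since
\begin{equation}\label{Qpos}
\xi\cdot Q[\xi'\otimes\xi']\xi=\EE[(\xi\cdot X\xi')\,\N(\xi\cdot X\xi')]\ge0\qquad(\xi,\xi'\in\R^d),
\end{equation}
we have $\xi\cdot Q[\Lambda]\xi\ge0$ for real symmetric $\Lambda\ge0$. Define
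\begin{equation}\label{Sigma}
\Lambda=(2\pi)^{-d}\int\xi\otimes\xi\,\chi^2r_E^2\,\hat G\,d\xi,\qquad
\hat\Sigma(\xi)=\mu\,\chi^2r_E^2\;\xi\cdot Q[\Lambda]\xi,\qquad\Phi=1-\hat T-\hat\Sigma .
\end{equation}
By Poisson's formula, $\sum_xb_x(v)e^{ix\cdot\xi}=i\xi\chi r_E\,e^{iv\cdot\xi}$ for $\xi\in(-\pi,\pi)^d$. Hence
\begin{equation}\label{Lam}
\Lambda=\sum_{x,y}(\EE G_{xy})\,b_x(v)\otimes b_y(v)\qquad\text{for every }v\in\R^d.
\end{equation}
So $|\Lambda|\lesssim N$ and $\|\hat\Sigma\|_{C^m}\lesssim\mu N$. Also $\Im\hat\Sigma\ge0$, because $\Im\hat G\ge0$.

\begin{lemma}\label{self}
Uniformly on $\mathbb T^d$,
\begin{equation}\label{sce}
\Phi\,\hat G=1+O\Big(\frac\mu\eta\big(\Delta+N(\e^\beta+\eta)\big)\Big).
\end{equation}
\end{lemma}
\doc By (\ref{GT}), $(I-\EE T)\EE G=I+\EE[(T-\EE T)G]$ and $D_wG=G(D_wT)G$. Applying (\ref{cov}) to the entries, we get
\[
\EE[(T-\EE T)G]=\EE[SG],\qquad S=\int(\N D_wT)\,G\,(D_wT)\,dw .
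\]
All sums and integrals converge absolutely by (\ref{DT1}). We make three replacements in $S_{xy}$ and measure each error in the norm $\|\cdot\|_2$. Note that $\mu\,dw=dv$ for $v=\e w$.

First replace $G$ by $\EE G$. By (\ref{DT1}) and H\"older's inequality with exponents $8,4,8$, the error is $O(\mu\Delta\br{x-y}^{-m})$.

Next replace both factors $D_wT$ according to (\ref{DT2}). The error is $O(\mu N(\e^\beta+\eta)\br{x-y}^{-m})$, and by (\ref{Lam}) we are left with
\[
\mu^2\int b_x(\e w)\cdot(\N X_w)\Lambda X_w\,b_y(\e w)\,dw .
\]

Finally, replace $(\N X_w)\Lambda X_w$ by its mean $Q[\Lambda]$. Lemma \ref{lln} bounds the square of the error by
\[
C\mu^2N^2\iint|b_x||b_y|(v)\,|b_x||b_y|(v')\,\Big(\frac{\e}{|v-v'|}\Big)^{1/2}dv\,dv'\lesssim\mu^2N^2\e^{1/2}\br{x-y}^{-m}.
\]
The result is $\Sigma_{xy}=\mu\int b_x\cdot Q[\Lambda]b_y\,dv$, which is the convolution with symbol $\hat\Sigma$. Thus
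\[
\|(S-\Sigma)_{xy}\|_2\lesssim\mu\varkappa\br{x-y}^{-m},\qquad\varkappa=\Delta+N(\e^\beta+\eta).
\]
By the inequalities of Minkowski and Young, $\EE\|(S-\Sigma)^*f\|^2\lesssim(\mu\varkappa)^2\|f\|^2$ for deterministic $f$. Since $\|G\|\lesssim\eta^{-1}$, the operator
\[
(I-\EE T-\Sigma)\EE G-I=\EE[(S-\Sigma)G]
\]
has norm $O(\mu\varkappa/\eta)$. Its symbol is $\Phi\hat G-1$. \qed

\pt{6.2} We compare $\Phi$ with the real function $\Phi_0=1-\chi^2r_E=(h-E)r_E$. Let $\mathcal U=\{\xi:|h(\xi)-E|<\la/200\}$. On $\mathcal U$ we have $\chi=1$ and $\xi\cdot\nabla\Phi_0\gtrsim1$, while $|\Phi_0|\gtrsim1$ outside $\mathcal U$. By (\ref{That}) and Lemma \ref{basic},
\begin{equation}\label{Phi}
\|\Phi-\Phi_0\|_{C^m}\lesssim\theta:=\e^{1/4}+\eta+\mu N,\qquad\|\Im\Phi\|_{C^m}\lesssim\eta+\mu N,
\end{equation}
and, if $\theta$ is small, $\Im\Phi\le-\eta/4$ on $\mathcal U$. For the second bound in (\ref{Phi}) we used that $\hat T$ is analytic in $z$ and real for real $z$.

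\begin{lemma}\label{model}
If $\theta$ is sufficiently small, then the following holds.

{\rm(a)} $\int_{\mathbb T^d}|\Phi|^{-1}d\xi\lesssim|\ln\eta|$.

{\rm(b)} $\int F\Phi^{-1}d\xi=\int F(\Phi_0-i0)^{-1}d\xi+O(\theta^{1/3}\|F\|_{C^1})$ for smooth $F$ on $\mathbb T^d$.

{\rm(c)} If $\mu N\le\eta$, then $|\int e^{ix\cdot\xi}\Phi^{-1}d\xi|\lesssim|\ln\eta|\br x^{-1/2}$ for $x\in\Z^d$.
\end{lemma}
\doc Away from the ellipsoid $h=E$, the function $1/\Phi$ is bounded in $C^m$ and equals $1/\Phi_0+O(\theta)$. So we may insert a cutoff function supported in $\mathcal U$. There $\Re\Phi$ serves as a radial coordinate, and $|\Phi|\gtrsim|\Re\Phi|+\eta$. This gives (a).

For (b), write $\Phi^{-1}=(\xi\cdot\nabla\Phi)^{-1}\,\xi\cdot\nabla\ln\Phi$ with $\arg\Phi\in(-\pi,0)$, and integrate by parts. Do the same for $\Phi_0-i0$. The coefficients of the two logarithms differ by $O(\theta\|F\|_{C^1})$. The logarithms themselves differ by $O(\theta^{1/2})$ where $|\Phi_0|>\theta^{1/2}$. On the remaining set each of them has $L^1$-norm $O(\theta^{1/2}|\ln\theta|)$.

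For (c), integrate first over the level surfaces $\Re\Phi=s$. They are $C^m$-close to ellipsoids, so their principal curvatures are bounded away from zero. By (\ref{Phi}), the amplitude $(s+i\Im\Phi)^{-1}$ has $C^m$-norm $O((|s|+\eta)^{-1})$. The method of stationary phase \cite[Chapter VIII]{St} bounds the surface integral by $C(|s|+\eta)^{-1}\br x^{-(d-1)/2}$. Now integrate in $s$ and recall that $d\ge2$. \qed

\section{Estimate of fluctuations and its corollaries}

\pt{7.1} For a random variable $V$ and a number $v>0$, both depending on $\e$ and on other parameters, we write $V\prec v$ if
\[
\|V\|_p\le C_{p,\alpha}\,\e^{-\alpha}v\qquad\text{for all }p<\infty,\ \alpha>0,
\]
uniformly in the parameters. Such relations can be multiplied, and they absorb factors $|\ln\e|$. They survive taking the maximum of $\e^{-C}$ variables. Let $\mathcal B=\{x\in\Z^d:|x|\le\mu^{-12}\}$.

\begin{lemma}\label{conc}
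Let $\eta\ge\mu^2$ and $\sum_{x\in\mathcal B}|G_{x0}|^4\prec M$ with $M\ge1$. Then $G_{xy}-\EE G_{xy}\prec(\mu M)^{1/2}$.
\end{lemma}
\doc Let $g_x(v)=\sum_{x'}|G_{x'x}|\br{x'-v}^{-m}$ with $m>d$. By (\ref{DT1}), $|D_wG_{xy}|\lesssim\mu\,\mathcal C_w^2g_x(\e w)g_y(\e w)$. H\"older's inequality gives
\[
\int|D_wG_{xy}|^2dw\lesssim\mu\,V_x^{1/2}V_y^{1/2},\qquad V_x=\sum_{x'}Z_{x'}|G_{x'x}|^4,\quad Z_{x'}=\int\mathcal C_{v/\e}^4\br{x'-v}^{-m}dv .
\]
All moments of $Z_x$ are bounded uniformly in $\e$ and $x$. Hence $\max_{\mathcal B}Z_x\prec1$, and $Z_*=\sup_xZ_x/\br x$ has bounded moments. By (\ref{ward}),
\[
\sum_{x\notin\mathcal B}Z_x|G_{x0}|^4\lesssim Z_*\,\eta^{-2}\mu^{12}\eta^{-4}\le Z_* .
\]
So $V_0\prec M$, and by stationarity $V_x\prec M$. Now apply (\ref{poin}). \qed

\pt{7.2} We first treat the case where $\eta$ is slightly larger than $\mu$.

\begin{lemma}\label{above}
For $\eta=\mu\e^{-\delta}$ we have $G_{xy}\prec\br{x-y}^{-1/2}+\e^\beta$.
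\end{lemma}
\doc Let $\mu\e^{-\delta}\le\eta\le\e^{\delta/8}$. We claim that for $0<s\lesssim\e^{-\delta/8}$
\begin{equation}\label{impr}
G_{xy}\prec\br{x-y}^{-1/2}+s\quad\Longrightarrow\quad G_{xy}\prec\br{x-y}^{-1/2}+\e^{\delta/4}s+\e^\beta .
\end{equation}
Put $n=1+s$, so that $G_{xy}\prec n$. Split the sum in Lemma \ref{conc} at $|x|=\e^{-1/2}$, and use the last bound in (\ref{ward}) for the outer part. This gives
\[
\sum_{x\in\mathcal B}|G_{x0}|^4\prec\e^{-d/2}n^4+(\e^{1/2}+s^2)\,n/\eta .
\]
Since $\mu/\eta\le\e^\delta$, Lemma \ref{conc} yields
\[
G_{xy}-\EE G_{xy}\prec\e^{1/2}n^2+(\e^\delta n)^{1/2}(\e^{1/4}+s)\lesssim\e^{1/4}+\e^{\delta/4}s .
\]
The same bound holds for $\Delta$. Further, $N\prec n$, so $\mu N\le\eta$ and $\mu N\le\e$ for small $\e$. Divide (\ref{sce}) by $\Phi$ and use Lemma \ref{model}(a),(c). We obtain
\[
\EE G_{xy}\prec\br{x-y}^{-1/2}+\Delta+\e^\beta,
\]
and (\ref{impr}) is proved.

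After a number of applications of (\ref{impr}) that depends only on $d$, the bound $G_{xy}\prec\e^{-\delta/8}$ turns into $G_{xy}\prec\br{x-y}^{-1/2}+\e^\beta$. The former bound holds for $\eta=\e^{\delta/8}$, by (\ref{ward}). If the latter holds for some $\eta$, then (\ref{transfer}) gives the former for every $\eta'\in[\e^{\delta/8}\eta,\eta]$. So we reach $\eta=\mu\e^{-\delta}$ in at most $8d/\delta$ steps. \qed

\pt{7.3} Now we pass to $\eta$ smaller than $\mu$, which corresponds to times longer than the scattering time. Put
\[
\Lambda_E=(2\pi)^{-d}\int\frac{\xi\otimes\xi\,\chi^2r_E}{h-E-i0}\,d\xi .
\]
This matrix depends smoothly on $E$. Since $\chi^2r_E=1$ on the ellipsoid $h=E$,
\begin{equation}\label{ImL}
\Im\Lambda_E=\frac{\pi}{(2\pi)^d}\int_{h(\xi')=E}\xi'\otimes\xi'\,\frac{dS(\xi')}{|\nabla h(\xi')|}.
\end{equation}

\begin{lemma}\label{below}
For $\eta=\mu\e^\delta$ we have $\Phi\hat G=1+O(\e^{\beta/3})$ and $\Lambda=\Lambda_E+O(\e^{\beta/4})$.
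\end{lemma}
\doc Let $G^0$ correspond to $\eta_0=\mu\e^{-\delta}$, and put $\kappa=\eta_0/\eta=\e^{-2\delta}$. By Lemma \ref{above} and (\ref{transfer}), $G_{xy}\prec\kappa$. Moreover,
\[
\max_{x,y\in\mathcal B}\frac{|G^0_{xy}|}{\br{x-y}^{-1/2}+\e^\beta}\prec1 .
\]
Let $\mathcal S$ be the random set of the $n=1/\e$ sites of $\mathcal B$ at which $|G_{x0}|$ is largest. For any set of $n$ sites and any $y$,
\[
\sum_{x\in\mathcal S}\br{x-y}^{-1/2}\lesssim n^{1-1/(2d)}\le n\e^\beta .
\]
Choose $f$ supported in $\mathcal S$, with $|f_x|\le1$ and $(G\one_0,f)=\sum_{\mathcal S}|G_{x0}|$. Then $(G^0\one_0,f)\prec n\e^\beta$ and $(\Im G^0f,f)\prec n^2\e^\beta$. By (\ref{transfer}),
\[
\max_{x\in\mathcal B\setminus\mathcal S}|G_{x0}|\le\frac1n\sum_{x\in\mathcal S}|G_{x0}|\prec\kappa\,\e^{\beta/2}.
\]
Together with (\ref{ward}), this gives
\[
\mu\sum_{x\in\mathcal B}|G_{x0}|^4\prec\mu n\kappa^4+\kappa^3\e^\beta\mu/\eta\lesssim\e^{\beta-8\delta}.
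\]
So $\Delta\prec\e^{\beta/2-4\delta}$ by Lemma \ref{conc}, while $N\prec\e^{-2\delta}$. The remainder in (\ref{sce}) is therefore $\prec\e^{\beta/2-5\delta}$, and hence it is $O(\e^{\beta/3})$.

Insert $\hat G=(1+O(\e^{\beta/3}))/\Phi$ into the definition (\ref{Sigma}) of $\Lambda$. Lemma \ref{model}(a),(b), in which now $\theta\lesssim\e^{1/4}$, gives the second assertion. \qed

\pt{7.4} {\bf Proof of (\ref{ray}).} Given a small $k\ne0$, choose $\e=2^{-n}$ so that $\xi=k/\e$ satisfies $\la/64\le h(\xi)<\la/16$. Then $\e$ is comparable with $|k|$, and $\chi(\xi)=1$. We write $h=h(\xi)$ and $\nu=\nu^\e_\xi$.

By (\ref{That}), $1-\hat T(\xi,z)=(h-z)/(1+h-z)+O(\e^{1/4})$, and this relation can be differentiated in $z$. So $1-\hat T(\xi,\cdot)$ has a unique real zero $E_*=h+O(\e^{1/4})$ near $h$, and
\[
1-\hat T(\xi,z)=(E_*-z)\big(1+O(\e^{1/4}+|z-E_*|)\big).
\]
Let $z=E+i\eta$ with $\eta=\mu\e^\delta$, where $E$ lies in the interval $\mathcal I=\{|E-E_*|\le\mu\e^{-\delta}\}$. Put $s=\xi\cdot Q[\Lambda_h]\xi$. By (\ref{gamma}), (\ref{Qpos}) and (\ref{ImL}),
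\begin{equation}\label{Ims}
\Im s=2\sqrt h\,\gamma(\xi)\ge0 .
\end{equation}
Lemma \ref{below} gives $\Phi=E_*-\mu s-z+O(\mu\e^{\beta/4})$. Since $|E_*-\mu s-z|\ge\eta$, the same lemma and (\ref{stiel}) yield
\begin{equation}\label{lor}
\int\frac{d\nu(E')}{E'-z}=\frac1{E_*-\mu s-z}+O\big(\mu^{-1}\e^{\beta/4-2\delta}\big),\qquad E\in\mathcal I .
\end{equation}

Take imaginary parts and divide by $\pi$. On the left we get the convolution of $\nu$ with the Cauchy density of half-width $\eta$. The main term on the right becomes the Cauchy density with center $E_0=E_*-\mu\Re s$ and half-width $\mu\Im s+\eta$. The latter has mass $1-O(\e^\delta)$ on $\mathcal I$. The remainder in (\ref{lor}) has integral $O(\e^{\beta/4-3\delta})=O(\e^\delta)$ over $\mathcal I$. Both sides are probability densities in $E$, so their distance in $L^1(\R)$ is $O(\e^\delta)$.

Two consequences follow. First, $\nu\{|E'-E_0|>2\mu\e^{-\delta}\}\lesssim\e^\delta$. Second, taking Fourier transforms and dividing by $e^{-\eta|t|}$, we get
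\begin{equation}\label{char}
\int e^{-it(E'-E_0)}d\nu(E')=e^{-\mu|t|\Im s}+O(\e^\delta)\qquad\text{for }|t|\lesssim\mu^{-1}\e^{-\delta}.
\end{equation}
For $|E'-E_0|\le2\mu\e^{-\delta}$ we have
\[
\sqrt{E'}=\sqrt{E_0}+\frac{E'-E_0}{2\sqrt{E_0}}+O(\mu^2\e^{-2\delta}).
\]
Now $U(k,t)=\int e^{-i\e t\sqrt{E'}}d\nu(E')$, and $|t|\le|k|^{-d-1-\delta}$ implies $\e|t|\lesssim\mu^{-1}\e^{-\delta}$. Hence (\ref{char}) gives
\[
U(k,t)=\exp\Big(-it\,\e\sqrt{E_0}-|t|\,\frac{\e\mu\Im s}{2\sqrt{E_0}}\Big)+O(\e^\delta).
\]
By (\ref{Ims}) and homogeneity, the damping rate here equals $\gamma(k)(1+O(\e^{1/4}))$. Replacing it by $\gamma(k)$ costs $O(\e^{1/4})$, uniformly in $t$. This proves (\ref{ray}) with $\omega(k)=\e\sqrt{E_0}$. \qed

\section{Expansion of the dispersion law}

It remains to prove (\ref{disp}). We now indicate the dependence of $\hat T$ on $\e$. For $|\xi|\le1$, the function $\hat T_\e$ is the symbol of $\EE R$. For $|\xi|\le1$ and $|z|\le\la/8$ put
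\[
F_\e(\xi,z)=\hat T_\e(\xi,z)^{-1}-1+z .
\]
This function is smooth, even in $\xi$ and real for real $z$. By (\ref{That}), $F_\e=h+O(\e^{1/4})$. The number $E_*$ from Section 7 solves $F_\e(\xi,E_*)=E_*$.

\begin{lemma}\label{two}
The function $F_\e(\xi,z)-4F_{2\e}(\xi/2,z/4)$ is $O(\e^d)$ in $C^m$.
\end{lemma}
\doc Let $R'=(A^\e+4\chi(\cdot/2)^2-z)^{-1}$. By dilation, the symbol of $\EE R'$ for $|\xi|\le1$ is $\frac14\hat T_{2\e}(\xi/2,z/4)$. We have $R-R'=R\Pi R'$ with $\Pi=4\chi(\cdot/2)^2-\chi^2$, and $\Pi=3$ for $|\xi|\le1$. Therefore
\[
\EE R-\EE R'=(\EE R)\Pi(\EE R')+\mathcal K,\qquad\mathcal K=\EE[(R-\EE R)\Pi(R'-\EE R')].
\]
Divide by the symbols of $\EE R$ and $\EE R'$, which are bounded away from zero for $|\xi|\le1$. We find that $4F_{2\e}(\xi/2,z/4)-F_\e(\xi,z)$ is the symbol of $\mathcal K$ divided by these two symbols.

Choose an even $\psi\in C_0^\infty$ equal to $1$ on the support of $\Pi$. By Lemma \ref{point}, the derivative $D_w$ of the kernel of $\chi R\psi$ satisfies (\ref{DT1}). By (\ref{poin}), the kernel of $\chi(R-\EE R)\psi$ is then $O(\mu^{1/2}\br{x-y}^{-m})$ in the norm $\|\cdot\|_2$. By dilation, the same is true for $\psi(R'-\EE R')\chi$. Hence the kernel of $\chi\mathcal K\chi$ is $O(\mu\br{x-y}^{-m})$ for $|z|\le\la/4$. This bounds the derivatives in $\xi$, and Cauchy's formula bounds those in $z$. \qed

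Put $f_\e(k,\zeta)=\e^2F_\e(k/\e,\zeta/\e^2)$, and give the monomial $k^\alpha\zeta^j$ the weight $|\alpha|+2j$. Let $n$ be the even one of the numbers $d$ and $d+1$. Fix a small dyadic $\e_0$ and write
\[
f_\e=f_{\e_0}+\sum_{\e\le\e'<\e_0}(f_{\e'}-f_{2\e'}),
\]
where $\e'$ runs over dyadic numbers. Expand each term at the origin up to weight $n$. Only even weights occur. By Lemma \ref{two}, a Taylor coefficient of weight $l$ of $f_{\e'}-f_{2\e'}$ is $O(\e'^{\,d+2-l})$. Since $n<d+2$, the sum of the Taylor polynomials over all $\e'<\e_0$ converges. Adding the Taylor polynomial of $f_{\e_0}$, we get a real polynomial $\tilde P(k,\zeta)$, even in $k$ and independent of $\e$. For $|k|\le\e$ and $|\zeta|\le\la\e^2/8$,
\begin{equation}\label{taylor}
|f_\e-\tilde P|\lesssim\sum_{\e'<\e}\sum_{l\le n}\e'^{\,d+2-l}\e^l+\sum_{\e\le\e'\le\e_0}\e'^{\,d+2}\Big(\frac\e{\e'}\Big)^{n+2}\lesssim\e^{d+2}L(\e).
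\end{equation}

Since $f_\e=h+O(\e^{9/4})$ on the same set, $\tilde P-h$ contains only terms of weight at least $4$. By the implicit function theorem, the equation $\zeta=\tilde P(k,\zeta)$ has a unique small solution $\zeta(k)=h(k)+O(|k|^4)$, which is analytic and even. Let $P$ be its Taylor polynomial of degree $n$, so that $\zeta(k)-P(k)=O(|k|^{n+2})$.

The number $\zeta_*=\e^2E_*$ satisfies $\zeta_*=f_\e(k,\zeta_*)$, and $\partial_\zeta\tilde P=O(\e^2)$ on the set considered. So (\ref{taylor}) gives $\zeta_*=\zeta(k)+O(\e^{d+2}L(\e))$. Finally, $\omega(k)^2=\e^2E_0=\zeta_*+O(\e^{d+2})$. This proves (\ref{disp}) and completes the proof of Theorem \ref{main}. \qed

\section{Some remarks}

\textbf{1.} The damping rate is strictly positive in the following case. Let $c_0\ge0$, $c_0\not\equiv0$, and let the matrix $a_0'$ be positive definite everywhere. Then $k\cdot Xk\ge0$. This variable cannot vanish almost surely for $k\ne0$, because the field $\sum_ik_i(e_i+\nabla\vp_i)$ has mean $k$. Since $\N$ is positive and injective, the integrand in (\ref{gamma}) is positive near $k'=k$, and so $\gamma(k)>0$. This covers isotropic media $a=\alpha(c_0*W)I$ with $\alpha'>0$ and any contrast. For them the time scale $\e^{-d}$ in Corollary \ref{cor} is exact.

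\medskip\noindent\textbf{2.} Formula (\ref{gamma}) has the form of Fermi's golden rule. In the Born approximation the scattering amplitude would be computed from the fluctuation of $a$ itself. Here it is computed from $X$, in which the correctors account for the local fields at any contrast.

\medskip\noindent\textbf{3.} The assumption $d\ge2$ is essential in Lemma \ref{model}(c). The exponent $\delta$ has not been optimized. Theorem \ref{main} describes the mean wave, and Corollary \ref{cor}(ii) gives the total size of the scattered part. We make no assertion about the distribution of this part in phase space, or about non-Gaussian fields.

\begin{thebibliography}{99}\small
\bibitem{AKM} S. Armstrong, T. Kuusi, J.-C. Mourrat, \emph{Quantitative Stochastic Homogenization and Large-Scale Regularity}, Springer, 2019.
\bibitem{BG} A. Benoit, A. Gloria, Long-time homogenization and asymptotic ballistic transport of classical waves, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 52 (2019).
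\bibitem{BDH} A. Black, R. Drogin, F. Hern\'andez, Self-consistent equations and quantum diffusion for the Anderson model, preprint, 2025.
\bibitem{DLS} T. Dohnal, A. Lamacz, B. Schweizer, Bloch-wave homogenization on large time scales and dispersive effective wave equations, \emph{Multiscale Model. Simul.} 12 (2014).
\bibitem{D} M. Duerinckx, Non-perturbative approach to the Bourgain--Spencer conjecture in stochastic homogenization, arXiv:2102.06319.
\bibitem{DGO} M. Duerinckx, A. Gloria, F. Otto, The structure of fluctuations in stochastic homogenization, \emph{Comm. Math. Phys.} 377 (2020).
\bibitem{DGR} M. Duerinckx, A. Gloria, M. Ruf, A spectral ansatz for the long-time homogenization of the wave equation, \emph{J. \'Ec. polytech. Math.} 11 (2024).
\bibitem{EY} L. Erd\H os, H.-T. Yau, Linear Boltzmann equation as the weak coupling limit of a random Schr\"odinger equation, \emph{Comm. Pure Appl. Math.} 53 (2000).
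\bibitem{EY2} L. Erd\H os, H.-T. Yau, \emph{A Dynamical Approach to Random Matrix Theory}, AMS, 2017.
\bibitem{GNO1} A. Gloria, S. Neukamm, F. Otto, A regularity theory for random elliptic operators, \emph{Milan J. Math.} 88 (2020).
\bibitem{GNO2} A. Gloria, S. Neukamm, F. Otto, Quantitative estimates in stochastic homogenization for correlated coefficient fields, \emph{Anal. PDE} 14 (2021).
\bibitem{LS} J. Lukkarinen, H. Spohn, Kinetic limit for wave propagation in a random medium, \emph{Arch. Ration. Mech. Anal.} 183 (2007).
\bibitem{M} H. L. Montgomery, \emph{Topics in Multiplicative Number Theory}, Springer, 1971.
\bibitem{MO} J.-C. Mourrat, F. Otto, Correlation structure of the corrector in stochastic homogenization, \emph{Ann. Probab.} 44 (2016).
\bibitem{NP} I. Nourdin, G. Peccati, \emph{Normal Approximations with Malliavin Calculus}, Cambridge Univ. Press, 2012.
\bibitem{NPR} I. Nourdin, G. Peccati, G. Reinert, Second order Poincar\'e inequalities and CLTs on Wiener space, \emph{J. Funct. Anal.} 257 (2009).
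\bibitem{P} S. E. Pastukhova, Estimates in homogenization of higher-order elliptic operators, \emph{Appl. Anal.} 95 (2016).
\bibitem{R} Lord Rayleigh, On the transmission of light through an atmosphere containing small particles in suspension, and on the origin of the blue of the sky, \emph{Phil. Mag.} 47 (1899).
\bibitem{St} E. M. Stein, \emph{Harmonic Analysis}, Princeton Univ. Press, 1993.
\bibitem{ZP} V. V. Zhikov, S. E. Pastukhova, On operator estimates for some problems in homogenization theory, \emph{Russ. J. Math. Phys.} 12 (2005).
\end{thebibliography}
\end{document}
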